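# UNIMODAL STEADY STATES AND CONDENSATION IN THE INVISCID LIMIT OF KOLMOGOROV'S PROBLEM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the steady two-dimensional Navier–Stokes equations with Kolmogorov's force $(\sin y,0)$ on a rectangular torus of aspect ratio $\alpha$. For every $\alpha<1$ and all small viscosities we construct solutions whose stream function has one maximum, one minimum, two saddles, and no other critical point. As the viscosity vanishes they accumulate on non-parallel Euler flows obeying a Prandtl–Batchelor law. This proves the unimodality conjecture of Kim and Okamoto for this force, in the optimal range of $\alpha$. Such limits were previously known on nearly square tori. We also obtain bounds that are uniform in $\alpha$. They show that on long tori the solutions consist of two jets perpendicular to the force, with more than sixty percent of the energy in the lowest Fourier mode.

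## 0 Introduction

In 1959 Kolmogorov proposed to study the small viscosity behavior of a two-dimensional fluid on a torus driven by a sinusoidal shear force, see [AM60]. The first loss of stability is well understood. When the torus is longer in the direction of the force than across it, the laminar flow becomes unstable [MS61] and secondary steady flows bifurcate from it [Iu65]. Otherwise it attracts all solutions [Iu65], [Ma86]. Much less is known about the secondary flows when the viscosity tends to zero. Global bifurcation theory does not describe their shape, nor does it say whether they keep away from the laminar flow and from the state of rest.

The computations of Okamoto and Shōji [OS93] and of Okamoto [Ok96] indicate that they converge to non-parallel Euler flows with internal layers. The problem of identifying these limits is raised in [Ok98]. Kim and Okamoto [KO10], [KO15] observed flows with a single pair of vortices, which they call *unimodal*, under a variety of forces. They conjectured that unimodal steady or time-periodic solutions exist at large Reynolds numbers whatever the force. On long tori, simulations show two wide jets across the forcing direction, joined by narrow vortical regions [LK14].

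The rigorous constructions of such limits that we know of concern nearly square tori. For a fixed aspect ratio sufficiently close to one, Gao and Lin [GL26] obtain two viscous branches with distinct non-smooth Euler limits (we rely here on the account in [CFGLL26]). Chen, Fei, Gao, Lin and Liu [CFGLL26] classify the steady flows in a regime where the aspect ratio tends to one with the viscosity, and find three non-laminar solutions on tori close to the square. In this article we treat all aspect ratios by a non-perturbative argument.

We now state the results. Let $\alpha>0$, $L=\pi/\alpha$ and $\mathbb T=(\mathbb R/2L\mathbb Z)\times(\mathbb R/2\pi\mathbb Z)$. We consider

$$-\nu\Delta u+(u\cdot\nabla)u+\nabla \mathsf P=\nu\,(g(y),0),\qquad \operatorname{div}u=0,\qquad \int_{\mathbb T}u=0, \tag{0.1}$$

where

$$g \text{ is smooth, odd, } 2\pi\text{-periodic, and } g(y)\ge c\sin y \text{ on } [0,\pi] \text{ for some } c>0. \tag{0.2}$$

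Kolmogorov's force is $g=\sin y$. The factor $\nu$ in front of the force is a normalization. It makes the laminar solution $(U(y),0)$ independent of $\nu$, where $U$ is odd and periodic with $-U''=g$. We define $\alpha_c>0$ by

$$\alpha_c^2=\sup\Big\{\int_0^\pi\Big(\frac gU\,\eta^2-\eta'^2\Big)dy\ ;\ \eta\in H^1(0,\pi),\ \int_0^\pi\eta^2dy=1\Big\}. \tag{0.3}$$

For $g=\sin y$ one has $\alpha_c=1$.

We write $u=(-\partial_y\psi,\partial_x\psi)$ and $\omega=-\Delta\psi$. We call $\psi$ unimodal if it has exactly four critical points, all non-degenerate: a maximum, a minimum and two saddles. Our main result, Theorem 4.1, shows that

$$\text{for every } 0<\alpha<\alpha_c \text{ and all small } \nu>0,\ (0.1) \text{ has a unimodal solution } \psi_\nu. \tag{0.4}$$

These solutions are precompact in $C^2$. Each limit point $\psi$ as $\nu\to0$ is again unimodal, and it is a steady Euler flow that satisfies

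$$\omega=F(\psi),\qquad F'(s)\int_{\{\psi>s\}}\omega=\int_{\{\psi>s\}}g'(y)\quad\text{for }\min\psi<s<\max\psi. \tag{0.5}$$

For $g=\sin y$ the range of $\alpha$ cannot be enlarged, see Remark 4.3.

Our second result concerns long tori, where the forcing acts on a scale much smaller than the domain. Let $\langle\cdot\rangle$ be the average over $\mathbb T$, and let $u_{\rm low}$ be the orthogonal projection of $u$ on the lowest mode $(0,\sin\alpha x)$. Theorem 5.1 gives absolute constants $c,C$ such that for $g=\sin y$, small $\alpha$, and then small $\nu$, the above solutions satisfy

$$\langle|u|^2\rangle\ge c,\qquad c\alpha\le\langle\omega^2\rangle\le C\alpha,\qquad \langle|u_{\rm low}|^2\rangle\ge\Big(\frac6{\pi^2}-C\alpha\Big)\langle|u|^2\rangle. \tag{0.6}$$

Thus the energy is at least of the order of the laminar energy, and most of it lies in a mode that is not forced. After rescaling, this yields steady condensates on the square torus under forcing at an arbitrarily high wave number (Corollary 5.2). For small $\alpha$ we also show that the limiting vorticity is not $C^2$ (Proposition 6.1).

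The proof of (0.4) views the vorticity as a scalar transported by a fast flow. Averaging along the streamlines leads to the effective problem (0.5). We show that the averaging is uniform enough to preserve the Leray–Schauder degree. We then compute the degree of (0.5) in a cone of functions that are monotone in both variables on a quarter of the torus. The main difficulty is to keep the solutions away from the boundary of this cone, and especially from its vertex, where the averaging degenerates. Lemma 3.2 achieves this, and it is also the key to (0.6).

Several ingredients are classical. The law (0.5) is the forced version of the Prandtl–Batchelor condition [Ba56], and was derived as a necessary condition by Okamoto [Ok94]. For a given flow, averaging and the role of first integrals in large drift limits are treated in [FW12, Chapter 8] and [BHN05]. The use of monotonicity and of cones in degree arguments goes back to, among others, [Da83] and [HK91].

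We do not prove uniqueness or stability of our solutions, nor that they lie on the first branch bifurcating from the laminar flow. The conjecture of Kim and Okamoto for general forces, such as $\sin\ell y$ with $\ell\ge2$, is not settled here.

The article is organized as follows. Section 1 introduces the fixed point formulation and its averaged version. Section 2 proves the averaging estimate. Section 3 contains the a priori bounds for the effective problem. Section 4 proves (0.4) and (0.5), and Section 5 proves (0.6). The short Section 6 deals with the loss of smoothness. Two elementary lemmas are placed in Appendices A and B. The letters $c,C$ denote positive constants that may change from place to place. Their dependence on parameters is specified in each section.

## 1 The set-up

In this section we write (0.1) as a fixed point problem and define its averaged counterpart. With $f=g'(y)$, equation (0.1) is equivalent to

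$$-\Delta\omega+\nu^{-1}u\cdot\nabla\omega=f. \tag{1.1}$$

In Sections 1 and 2 we only use that $f$ is smooth, has mean zero, and is invariant under $z=(x,y)\mapsto-z$.

We introduce the spaces

$$\mathcal X=\Big\{\psi\in C^2(\mathbb T);\ \psi(-z)=\psi(z),\ \int\psi=0\Big\},\qquad \mathcal Y=\{\psi\in\mathcal X;\ \psi(-x,y)=\psi(x,y)\}. \tag{1.2}$$

The four points of $\Lambda=\{0,L\}\times\{0,\pi\}$ are critical for every $\psi\in\mathcal X$. We write $d(z)$ for the distance from $z$ to $\Lambda$. We let $\mathcal M$ be the set of unimodal $\psi\in\mathcal X$ with maximum at $(0,0)$ and minimum at $(L,\pi)$.

With $Q=(0,L)\times(0,\pi)$ and

$$p=-\partial_y\psi,\qquad q=-\partial_x\psi, \tag{1.3}$$

we define the cone

$$\mathcal K=\{\psi\in\mathcal Y;\ \text{for some }c>0,\ p\ge c\sin y\text{ and }q\ge c\sin\alpha x\text{ on }Q\}. \tag{1.4}$$

For $\psi\in\mathcal Y$, the function $p$ vanishes on the horizontal sides of $Q$, the function $q$ vanishes on the vertical sides, and the Hessian is diagonal on $\Lambda$. It follows that $\mathcal K$ is open in $\mathcal Y$ and contained in $\mathcal M$.

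Given $\psi\in\mathcal X$ and $\nu>0$, the Lax–Milgram theorem provides a unique mean-zero $\theta_\nu=\theta_\nu(\psi)$ in $H^1$ such that

$$-\Delta\theta_\nu+\nu^{-1}u\cdot\nabla\theta_\nu=f. \tag{1.5}$$

By uniqueness it is invariant under $z\mapsto-z$. Testing with $\theta_\nu$ and then using the equation gives

$$\|\theta_\nu\|_{H^1}\le C,\qquad\|\theta_\nu\|_{H^2}\le C(1+\nu^{-1}\|u\|_\infty), \tag{1.6}$$

where $C$ depends on $f$ and $\alpha$. The same two steps applied to differences show that $\theta_\nu(\psi)\in H^2$ depends continuously on $(\nu,\psi)$. We set

$$\Phi_\nu(\psi)=(-\Delta)^{-1}\theta_\nu(\psi)\in\mathcal X. \tag{1.7}$$

By elliptic regularity, the fixed points of $\Phi_\nu$ are smooth solutions of (1.1).

We turn to the averaged map. For $\psi\in\mathcal M$ and $s$ in $I=(\min\psi,\max\psi)$, let

$$m(s)=\int_{\{\psi>s\}}f,\qquad\Gamma(s)=\int_{\{\psi>s\}}\omega. \tag{1.8}$$

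For a regular value $s$, the divergence theorem gives $\Gamma(s)=\int_{\{\psi=s\}}|\nabla\psi|$.

**Lemma 1.1.** *The set $\mathcal M$ is open in $\mathcal X$. The functions $m$ and $\Gamma$ are jointly continuous in $(s,\psi)$, and $\Gamma>0$ on $I$. Each $\psi_0\in\mathcal M$ has a bounded neighborhood $\mathcal N\subset\mathcal M$ on which, with uniform constants,*

$$c\,d\le|\nabla\psi|\le C\,d,\qquad|m|\le C\,\Gamma,\qquad|\nabla\psi|^2\le C\,\Gamma(\psi). \tag{1.9}$$

*A regular level set of $\psi\in\mathcal M$ is either one closed curve, or two closed curves exchanged by $z\mapsto-z$.*

*Proof.* We have $|\nabla\psi_0|\ge cd$ and $|\nabla(\psi-\psi_0)|\le C\|\psi-\psi_0\|_{C^2}\,d$. This gives the openness and the first bound in (1.9).

Level sets have measure zero, so the continuity follows by dominated convergence. For $s\in I$, the set $\{\psi=s\}$ contains a regular point. Hence $\int_{\{\psi=s'\}}|\nabla\psi|$ is bounded below for regular $s'$ near $s$, and $\Gamma(s)>0$.

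If $\mathcal N$ is small, there is a disc around the origin on which all $\psi\in\mathcal N$ are uniformly concave. There is also a $\delta>0$ such that this disc contains $\{\psi>\max\psi-\delta\}$. For $s>\max\psi-\delta$ we then have $\Gamma(s)\ge c|\{\psi>s\}|\ge c|m(s)|$. If $\psi(z)=s$, the set $\{\psi>s\}$ contains a disc of radius $c|z|$. The last two bounds of (1.9) follow for these levels. Levels near the minimum are handled in the same way, since $f$ and $\omega$ have mean zero. On the remaining levels $\Gamma\ge c$ by continuity, after shrinking $\mathcal N$.

Finally, $\{\psi>s\}$ and $\{\psi<s\}$ are connected, because each of their components contains a local maximum, respectively a local minimum. The quotient of $\mathbb T$ by $z\mapsto-z$ is a sphere. A regular level set avoids $\Lambda$, so it projects to a union of disjoint circles whose complement has two components. By the Jordan curve theorem there is only one circle. This proves the last claim. ∎

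For $\psi\in\mathcal M$ we can now define

$$\theta_0(\psi)=F(\psi),\quad\text{where }F'=m/\Gamma\text{ and }\int F(\psi)=0,\qquad\Phi_0(\psi)=(-\Delta)^{-1}\theta_0(\psi). \tag{1.10}$$

The fixed points of $\Phi_0$ are the solutions of (0.5) in $\mathcal M$. By (1.9), the functions $\theta_0(\psi)$, $\psi\in\mathcal N$, are uniformly Lipschitz.

## 2 Averaging along streamlines

In this section we show that $\Phi_\nu$ converges to $\Phi_0$ in $C^2$, locally uniformly on $\mathcal M$. Convergence of $\theta_\nu$ in $H^1$ would just fail to give this. An algebraic rate, however small, closes the gap by interpolation. We fix $\mathcal N$ as in Lemma 1.1. Constants depend on $\mathcal N$, $f$ and $\alpha$.

**Proposition 2.1.** *Let $r=68/33$, so that $r>2$. For $\psi\in\mathcal N$ and $0<\nu\le1$,*

$$\|\theta_\nu(\psi)-\theta_0(\psi)\|_{W^{1,r}}\le C\nu^{1/17}. \tag{2.1}$$

*Consequently, $(\nu,\psi)\mapsto\Phi_\nu(\psi)$ is continuous from $[0,1]\times\mathcal N$ into $W^{3,r}$, and its image is precompact in $\mathcal X$.*

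*Proof.* We begin with a bound on the periods of the flow. For a regular value $s$, set $T(s)=\int_{\{\psi=s\}}|\nabla\psi|^{-1}$, and let $\delta$ be the distance from $s$ to $\psi(\Lambda)$. On $\{\psi=s\}$ we have $\delta\le Cd^2\le C|\nabla\psi|^2$. The divergence of the field $\nabla\psi/(|\nabla\psi|^2+\delta)$ is at most $C/(d^2+\delta)$ in absolute value. Integrating it over $\{\psi>s\}$ gives

$$T(s)\le C\int_{\{\psi=s\}}\frac{|\nabla\psi|}{|\nabla\psi|^2+\delta}\le C\log(2+1/\delta).$$

By the coarea formula it follows that

$$\int_{\mathbb T}(1+T(\psi))^4=\int_I(1+T)^4\,T\,ds\le C. \tag{2.2}$$

Next we examine $h=f+\Delta\theta_0$. By the coarea formula, $m$ and $\Gamma$ are absolutely continuous, and $C^1$ at regular values. Differentiating $\Gamma F'=m$ yields

$$\Gamma(s)F''(s)=\int_{\{\psi=s\}}\frac{F'(s)\,\omega-f}{|\nabla\psi|}. \tag{2.3}$$

Thus $|F''|\le CT/\Gamma$, and $F'\in W^{1,4}_{\rm loc}(I)$. Since $T\in L^2(I)$, approximation of $F'$ by smooth functions justifies the chain rule away from the two extrema. These two points are removable, because $\nabla\theta_0$ is bounded. Hence, in the sense of distributions on $\mathbb T$,

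$$h=f+F''(\psi)|\nabla\psi|^2-F'(\psi)\,\omega,\qquad|h|\le C(1+T(\psi)), \tag{2.4}$$

where the bound uses (1.9).

By (2.3), the integral of $h/|\nabla\psi|$ over a regular level set vanishes. The function $h$ is invariant under $z\mapsto-z$. So, by the last claim of Lemma 1.1, the integral also vanishes over each component of the level set.

Let $\phi_t$ be the flow of $u$. It consists of area preserving $C^1$ diffeomorphisms. We have just shown that $h$ has zero time average on every orbit in a regular level set. Such an orbit has period at most $T(s)$. By (2.2) and (2.4), we obtain for $\tau\ge1$

$$\|h_\tau\|_2\le C/\tau,\qquad\text{where }h_\tau=\frac1\tau\int_0^\tau h\circ\phi_t\,dt. \tag{2.5}$$

Now let $w=\theta_\nu-\theta_0$. Since $u\cdot\nabla\theta_0=0$, we have $-\Delta w+\nu^{-1}u\cdot\nabla w=h$. Therefore

$$\|\nabla w\|_2^2=\int hw,\qquad\|w\|_{H^1}\le C,\qquad\|u\cdot\nabla w\|_{H^{-1}}\le C\nu. \tag{2.6}$$

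For $|t|\le1$, composition with $\phi_t$ is uniformly bounded on $H^1$, and by duality on $H^{-1}$. So the function

$$w\circ\phi_t-w=\int_0^t(u\cdot\nabla w)\circ\phi_{t'}\,dt'$$

has norm at most $C$ in $H^1$ and at most $C\nu$ in $H^{-1}$. Its $L^2$ norm is thus at most $C\nu^{1/2}$. As the flow preserves area, the triangle inequality gives $\|w\circ\phi_t-w\|_2\le C\tau\nu^{1/2}$ for $|t|\le\tau$. We find that

$$\|\nabla w\|_2^2=\int h_\tau w+\frac1\tau\int_0^\tau\!\!\int h\,(w-w\circ\phi_{-t})\,dz\,dt\le\frac C\tau+C\tau\nu^{1/2}.$$

The choice $\tau=\nu^{-1/4}$ yields $\|\nabla w\|_2\le C\nu^{1/8}$. Moreover $\|\nabla w\|_4\le C/\nu$, by (1.6) and the Lipschitz bound on $\theta_0$. Hölder's inequality $\|\nabla w\|_r\le\|\nabla w\|_2^{16/17}\|\nabla w\|_4^{1/17}$ now proves (2.1).

The map $(\nu,\psi)\mapsto\Phi_\nu(\psi)\in W^{3,r}$ is continuous for $\nu>0$. By (2.1) it is also continuous at $\nu=0$, and it is bounded. Since $W^{3,r}$ embeds compactly in $C^2$, the last claim follows. ∎

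## 3 Controls on the effective problem

In this section we deform $\Phi_0$ to a constant map, and show that its fixed points in $\mathcal K$ stay in a compact subset of $\mathcal K$ during the deformation. We assume $0<\alpha<\alpha_c$. Constants depend only on $g$, unless a dependence on $\alpha$ is displayed. This distinction will matter in Section 5.

In this section integrals and norms are taken over $Q$. For $\psi\in\mathcal Y$ this divides $m$ and $\Gamma$ by four and leaves $F$ unchanged.

Let $\zeta=\cos\alpha x+\cos y$, and define

$$\Psi_t(\psi)=(1-t)\Phi_0(\psi)+t(-\Delta)^{-1}\zeta,\qquad\Sigma=\{(t,\psi)\in[0,1]\times\mathcal K;\ \psi=\Psi_t(\psi)\}. \tag{3.1}$$

We first collect some properties of a point $(t,\psi)\in\Sigma$. We write

$$\theta=(1-t)F(\psi),\qquad V=(1-t)F'(\psi),\qquad\text{so that}\quad\omega=\theta+t\zeta,\quad\nabla\theta=V\nabla\psi. \tag{3.2}$$

The set $D_s=Q\cap\{\psi>s\}$ has the form $\{0<y<y_s(x)\}$, with $0\le y_s\le\pi$. We denote its area by $A(s)$. Then

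$$m(s)=\int_0^Lg(y_s(x))\,dx\ge0,\qquad\text{and hence }V\ge0. \tag{3.3}$$

Since $\omega$ is Lipschitz, $\psi$ lies in $W^{3,k}$ for every finite $k$. Differentiating (3.2) gives

$$-\Delta p=Vp+t\sin y,\qquad-\Delta q=Vq+t\alpha\sin\alpha x. \tag{3.4}$$

In particular, Lemma A.1 applies to $p$ on the strip $\mathbb R\times(0,\pi)$, with

$$a(x)=\int_0^\pi(Vp+t\sin y)\sin y\,dy=\int_0^\pi\omega\cos y\,dy,\qquad b(x)=\int_0^\pi p\sin y\,dy. \tag{3.5}$$

Integrating $-b''+b=a$ over $(0,L)$, we obtain

$$\beta:=\int p\sin y=\int Vp\sin y+t|Q|/2. \tag{3.6}$$

For $G(s)=s$ or $G=F$, the coarea formula and (1.10) give

$$\int G'(\psi)F'(\psi)|\nabla\psi|^2=\int_IG'm\,ds=\int g'\,G(\psi)=\int g\,G'(\psi)\,p.$$

These are the energy and enstrophy balances

$$\int\omega\theta=\int V|\nabla\psi|^2=(1-t)\int gp,\qquad\int|\nabla\theta|^2=(1-t)\int gVp. \tag{3.7}$$

Finally, set $N=\|\omega\|_{H^1}$. By Fourier series, $N=\|\nabla^2\psi\|_{H^1}$. Note that $L\ge\pi/\alpha_c$. The Sobolev and Morrey inequalities on rectangles of bounded size, together with $p(x,0)=0$, yield

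$$\|\omega\|_4+\|p\|_\infty\le CN,\qquad|\nabla\psi(z)-\nabla\psi(z')|\le CN|z-z'|^{7/8}\quad\text{for }|z-z'|\le\pi. \tag{3.8}$$

The monotonicity of $\psi$ limits the size of $V$. This is an instance of the Allegretto–Piepenbrink principle. We write

$$\mathcal E(\xi,\eta)=\int(\nabla\xi\cdot\nabla\eta-V\xi\eta). \tag{3.9}$$

**Lemma 3.1.** *If $\xi\in H^1(Q)$ vanishes on both horizontal sides of $Q$, or on both vertical sides, then $\mathcal E(\xi,\xi)\ge0$.*

*Proof.* By density we may take $\xi$ Lipschitz. In the first case we multiply the equation for $p$ by $\xi^2/(p+\varepsilon)$, with $\varepsilon>0$. There is no boundary term, because $\partial_xp=0$ on the vertical sides. We get

$$\int\frac{Vp\,\xi^2}{p+\varepsilon}\le\int\Big(\frac{2\xi\,\nabla\xi\cdot\nabla p}{p+\varepsilon}-\frac{\xi^2|\nabla p|^2}{(p+\varepsilon)^2}\Big)\le\int|\nabla\xi|^2,$$

and we let $\varepsilon\to0$. In the second case we use $q$ in place of $p$. ∎

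The next lemma is the main estimate. If the flow is weak, then $V$ is large inside each vortex, and Lemma 3.1 forces the vortex to be thin. But $\psi$ varies very little across a thin vortex, and therefore also along it.

**Lemma 3.2.** *If $(t,\psi)\in\Sigma$ and $t\le1/2$, then*

$$b(0)+b(L)\le CN^{5/2}. \tag{3.10}$$

*Proof.* Replacing $\psi$ by $-\psi(L-x,\pi-y)$ and $g$ by $g(\pi-y)$ preserves our assumptions and exchanges $b(0)$ and $b(L)$. So it suffices to bound $b(0)$.

Let $s_0=\psi(0,3\pi/4)$. For $s\ge s_0$ we have $y_s\le3\pi/4$, so (0.2) and (3.3) give $m(s)\ge cA(s)$. On the other hand $\Gamma(s)\le A(s)^{3/4}\|\omega\|_4$. By (3.8) we conclude that

$$V\ge cN^{-1}A(\psi)^{1/4}\qquad\text{on }Q\cap\{\psi\ge s_0\}. \tag{3.11}$$

Let $\rho=\min(1,L)$, and let $\delta$ be the largest number in $(0,\rho]$ with $\psi(\delta,\pi/2)\ge s_0$. By monotonicity, $\psi\ge s_0$ on $B=(0,\delta)\times(\pi/4,\pi/2)$. The set where $A(\psi)<|B|/2$ has area $|B|/2$. Thus $A(\psi)\ge|B|/2$ on at least half of $B$, and (3.11) gives

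$$\int_BV\ge cN^{-1}\delta^{5/4}.$$

Lemma 3.1 with $\xi=(2-x)_+\sin y$ gives $\int_BV\le C$. Hence

$$\delta\le CN^{4/5}. \tag{3.12}$$

If $\delta=\rho$, then $N\ge c$, and (3.8) gives $b(0)\le CN\le CN^{5/2}$.

If $\delta<\rho$, then $\psi(\delta,\pi/2)=s_0$. We use (A.2), then (3.8) with $q(0,\cdot)=0$, and then (3.12), to find

$$c\,b(0)\le\int_{\pi/2}^{3\pi/4}p(0,y)\,dy=\psi(0,\pi/2)-s_0=\int_0^\delta q(x,\pi/2)\,dx\le CN\delta^{15/8}\le CN^{5/2}.$$

This proves (3.10). ∎

**Proposition 3.3.** *The set $\Sigma$ is a compact subset of $[0,1]\times\mathcal K$.*

*Proof.* We first show that on $\Sigma$

$$\beta\ge c(\alpha). \tag{3.13}$$

For $t\ge1/2$ this follows from (3.6). Suppose $t\le1/2$. Since $g\le C\sin y$ on $[0,\pi]$, (3.6) and (3.7) give $\|\nabla\theta\|_2^2+t^2\le C(\alpha)\beta$. By Poincaré's inequality, $N^2\le C(\alpha)\beta$. Then (A.1) and Lemma 3.2 yield

$$\beta=\int_0^Lb\,dx\le Le^Lb(0)\le C(\alpha)\beta^{5/4}.$$

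As $\beta>0$, (3.13) follows.

We next show that

$$V\le C(\alpha). \tag{3.14}$$

Since $\int Vp\sin y=\int\theta\cos y$, (3.6) and (3.13) give $\|\theta\|_1+t\ge c(\alpha)$. We bound from below both terms of

$$\Gamma(s)=\int_{D_s}\theta+t\int_{D_s}\zeta.$$

The first integral is a concave function of $A(s)$, because $F$ is non-decreasing. It vanishes at $A=0$ and at $A=|Q|$, and its maximum is $\|\theta\|_1/2$. It is therefore at least

$$\frac{\|\theta\|_1}{2|Q|}\min(A(s),|Q|-A(s))\ge c(\alpha)\|\theta\|_1\,m(s).$$

For the second integral, integration in $x$ shows that $\int_{D_s}\cos\alpha x\ge0$, while $\int_{D_s}\cos y=\int_0^L\sin y_s(x)\,dx\ge c\,m(s)$. Thus $\Gamma\ge c(\alpha)m$, which proves (3.14).

Since $Vp\le|\nabla\theta|$, (3.7) gives $\|\nabla\theta\|_2\le\|g\|_2$. So $N$ and $\|\nabla\psi\|_\infty$ are at most $C(\alpha)$. By (3.2) and (3.14), the functions $\omega$ are uniformly Lipschitz. Any sequence $(t_n,\psi_n)$ in $\Sigma$ therefore has a subsequence converging to some $(t,\psi)$ in $[0,1]\times\mathcal Y$. As $\Phi_0$ is continuous on $\mathcal K$, it only remains to see that $\psi\in\mathcal K$.

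By (A.1), (A.2) and (3.13), we have $p\ge c(\alpha)\sin y$ on $Q$. Lemma A.1 applied to $(x,y)\mapsto q_n(y/\alpha,x/\alpha)$ gives, in the limit,

$$q\ge c(\alpha)\Big(\int q\sin\alpha x\Big)\sin\alpha x\qquad\text{on }Q.$$

Hence $\psi\in\mathcal K$ unless $q=0$.

Suppose that $q=0$. Testing the second equation in (3.4) with $\sin\alpha x$ shows that $t=0$. The function $\psi$ depends only on $y$ and is strictly decreasing on $[0,\pi]$. By dominated convergence, at each $z=(x,y)\in Q$,

$$m_n(\psi_n(z))\to Lg(y),\qquad\Gamma_n(\psi_n(z))\to Lp(y)>0.$$

So $V_n\to g/p$ pointwise, and boundedly by (3.14). The first equation in (3.4) becomes $-p''=g$, that is, $p=U$. We now pass to the limit in Lemma 3.1 with $\xi=\eta(y)\sin\alpha x$. This gives

$$\int_0^\pi\frac gU\,\eta^2dy\le\int_0^\pi(\eta'^2+\alpha^2\eta^2)\,dy\qquad\text{for all }\eta\in H^1(0,\pi),$$

which contradicts $\alpha<\alpha_c$. ∎

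## 4 The existence result

In this section we prove our main result. We denote the set of monotone solutions of (0.5) by

$$\mathcal S=\{\psi\in\mathcal K;\ \psi=\Phi_0(\psi)\}. \tag{4.1}$$

**Theorem 4.1.** *Assume (0.2) and $0<\alpha<\alpha_c$. Then $\mathcal S$ is non-empty and compact. There exist $\nu_0>0$ and a compact connected set $\mathcal C\subset[0,\nu_0]\times\mathcal M$, which projects onto $[0,\nu_0]$, such that for $(\nu,\psi)\in\mathcal C$:*

*(i) if $\nu>0$, then $\psi$ is the stream function of a smooth unimodal solution of (0.1);*

*(ii) if $\nu=0$, then $\psi\in\mathcal S$.*

*In particular, if $(\nu_n,\psi_n)\in\mathcal C$ and $\nu_n\to0$, a subsequence of $\psi_n$ converges in $C^2$ and in $H^3$ to an element of $\mathcal S$.*

We use the Leray–Schauder degree $\deg_{\mathcal Z}(\Phi,O)$ of $\mathrm{Id}-\Phi$ at $0$. Here $O$ is a bounded open set in a Banach space $\mathcal Z$, and $\Phi:\overline O\to\mathcal Z$ is continuous and compact, with no fixed point on $\partial O$. Besides normalization, excision and homotopy invariance, we need two standard facts, see [De85, §8] and [Maw99].

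*Reduction.* If $\Phi$ takes its values in a closed subspace $\mathcal Z'$, then $\deg_{\mathcal Z}(\Phi,O)=\deg_{\mathcal Z'}(\Phi,O\cap\mathcal Z')$.

*Continuation.* If a compact homotopy on $[0,\nu_0]\times\overline O$ has no fixed point on $\partial O$ and has non-zero degree, then its fixed point set contains a compact connected set that projects onto $[0,\nu_0]$.

The reflection $\psi^*(x,y)=\psi(-x,y)$ is a symmetry of the effective problem, but not of (1.1). Thus $\Phi_0$ maps $\mathcal K$ into $\mathcal Y$, whereas $\Phi_\nu$ in general does not. The following lemma lets us pass from $\mathcal Y$ to $\mathcal X$. We set $\Pi\psi=(\psi+\psi^*)/2$, and write $O_\varepsilon$ for the open $\varepsilon$-neighborhood of $\mathcal S$ in $\mathcal X$. By Proposition 3.3, $\mathcal S$ is compact. So for small $\varepsilon$, the closure $\overline{O_\varepsilon}$ is covered by finitely many of the neighborhoods $\mathcal N$ of Lemma 1.1, and $\overline{O_\varepsilon}\cap\mathcal Y\subset\mathcal K$.

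**Lemma 4.2.** *Let $\varepsilon$ be small. If $\psi\in\overline{O_\varepsilon}$ and $\sigma\in[0,1]$ satisfy*

$$\psi=\sigma\Phi_0(\psi)+(1-\sigma)\Pi\Phi_0(\psi), \tag{4.2}$$

*then $\psi\in\mathcal S$.*

*Proof.* A solution of (4.2) in $\mathcal K$ belongs to $\mathcal S$. If the claim fails, there are therefore solutions $(\sigma_n,\psi_n)$ converging to $(\sigma,\psi)$, with $\psi\in\mathcal S$ and $w_n=\psi_n-\psi_n^*\ne0$.

The function $w_n$ is periodic and odd in each variable, so it vanishes on $\partial Q$. It solves

$$-\Delta w_n=\sigma_n\big(F_n(\psi_n)-F_n(\psi_n^*)\big)=\sigma_nW_nw_n,\qquad W_n=\int_0^1F_n'(\psi_n^*+\lambda w_n)\,d\lambda.$$

By Lemma 1.1, $W_n$ converges boundedly and pointwise on $Q$ to $V=F'(\psi)$. Along a subsequence, $w_n/\|\nabla w_n\|_{L^2(Q)}$ converges to some $w$, weakly in $H_0^1(Q)$ and strongly in $L^2(Q)$. Testing the equation with $w_n$ gives

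$$\int_Q|\nabla w|^2\le1=\sigma\int_QVw^2.$$

So $w\ne0$ and $\mathcal E(|w|,|w|)\le0$.

By Lemma 3.1 and the Cauchy–Schwarz inequality, $\mathcal E(|w|,\xi)=0$ for every $\xi\in H^1(Q)$ that vanishes on the horizontal sides. Hence the even periodic extension of $|w|$ in $x$ solves $-\Delta|w|=V|w|\ge0$ on $\mathbb R\times(0,\pi)$. It is continuous by elliptic regularity, and it vanishes on the interior segment $x=0$. The strong minimum principle gives $w=0$, a contradiction. ∎

*Proof of Theorem 4.1.* By Proposition 3.3, the projection of $\Sigma$ on $\mathcal K$ is compact. Let $O$ be a small open neighborhood of it in $\mathcal Y$, with $\overline O\subset\mathcal K$. By Proposition 2.1, $\Psi_t$ is a compact homotopy on $\overline O$. It has no fixed point on $\partial O$. The map $\Psi_1$ is constant, and its value $\alpha^{-2}\cos\alpha x+\cos y$ belongs to $\mathcal K$, hence to $O$. Therefore

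$$\deg_{\mathcal Y}(\Phi_0,O)=\deg_{\mathcal Y}(\Psi_1,O)=1.$$

In particular $\mathcal S$ is non-empty. Fix a small $\varepsilon$. Lemma 4.2, reduction and excision successively give

$$\deg_{\mathcal X}(\Phi_0,O_\varepsilon)=\deg_{\mathcal X}(\Pi\Phi_0,O_\varepsilon)=\deg_{\mathcal Y}(\Phi_0,O_\varepsilon\cap\mathcal Y)=1. \tag{4.3}$$

By Proposition 2.1, $\Phi_\nu$ is a compact homotopy on $[0,1]\times\overline{O_\varepsilon}$. Its fixed point set is compact, and by Lemma 4.2 the section of this set at $\nu=0$ is $\mathcal S$. So there is $\nu_0>0$ such that $\Phi_\nu$ has no fixed point on $\partial O_\varepsilon$ for $\nu\le\nu_0$. Continuation and (4.3) now provide $\mathcal C$.

The last claim follows from the compactness of $\mathcal C$ and the continuity of $\Phi_\nu(\psi)$ with values in $W^{3,r}$. ∎

**Remark 4.3.** 1) Let $g=\sin y$. Testing (1.1) with $\psi$ and with $\omega$ gives $\|\omega\|_2=\|\nabla\omega\|_2$. If $\alpha\ge1$, this forces $-\Delta\psi=\psi$. The transport term then vanishes and the flow is laminar. This classical argument shows that the range $\alpha<1$ is optimal.

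2) Theorem 4.1 remains true, with the same set $\mathcal S$, if one adds to $f$ any smooth function that is odd in each variable. An example is $\sin(k\alpha x)\sin(\ell y)$, with any amplitude and any integers $k,\ell$. Indeed, Sections 1 and 2 and the proof of Lemma 4.2 allow such an $f$, and the added term does not contribute to $m$ when $\psi\in\mathcal Y$. □

## 5 Condensation on long tori

In this section $g=\sin y$, and constants are absolute. We prove (0.6).

**Theorem 5.1.** *There exist $\alpha_0,c,C>0$ such that for $0<\alpha\le\alpha_0$ every $\psi\in\mathcal S$ satisfies*

$$\langle|u|^2\rangle\ge c,\qquad c\alpha\le\langle\omega^2\rangle\le C\alpha,\qquad\langle|u_{\rm low}|^2\rangle\ge\Big(\frac6{\pi^2}-C\alpha\Big)\langle|u|^2\rangle, \tag{5.1}$$

*as well as $\psi(0,\pi)>\psi(L,0)$. For some $\nu_1(\alpha)>0$, the same holds for all $(\nu,\psi)\in\mathcal C$ with $\nu\le\nu_1(\alpha)$.*

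*Proof.* The last sentence follows from the first by the compactness of $\mathcal C$, after halving $c$ and doubling $C$. So let $\psi\in\mathcal S$. We use the notation of Section 3, with $t=0$. By (3.6) and (3.7),

$$\beta=\int Vp\sin y=\int V|\nabla\psi|^2=\|\omega\|_2^2=\|\nabla\omega\|_2^2=N^2/2. \tag{5.2}$$

Let $\chi(x)$ be smooth, with values in $[0,1]$, equal to $0$ at $x=0,L$ and to $1$ on $[1,L-1]$, and with $|\chi'|+|\chi''|\le C$. Let $E$ be the part of $Q$ where $x\notin[1,L-1]$.

*An upper bound on $\beta$.* By (5.2) and the Cauchy–Schwarz inequality, $\beta^2\le\beta\int V\sin^2y$. We have $\sin y\le\chi+(1-\chi)\sin y$. Lemma 3.1 applies to both terms on the right, and both have bounded Dirichlet integral. Thus

$$\beta\le C. \tag{5.3}$$

*A lower bound on $\beta$.* Testing the equation for $p$ with $\chi^2p$ gives $\mathcal E(\chi p,\chi p)=\int\chi'^2p^2$. Also $\mathcal E(\chi,\chi)\le C$, and an integration by parts gives

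$$\mathcal E(\chi p,\chi)=-\int\chi\chi''p-\int V\chi^2p.$$

Both $\chi$ and $\chi p$ vanish on the vertical sides. By Lemma 3.1, we may apply the Cauchy–Schwarz inequality to $\mathcal E(\chi p,\chi)$. It yields

$$\int V\chi^2p\le C\|p\|_{L^2(E)}. \tag{5.4}$$

Set $b_*=b(0)+b(L)$. By (A.3) and (3.8),

$$\|p\|_{L^2(E)}\le\|p\|_{L^{3/2}(E)}^{3/4}\|p\|_\infty^{1/4}\le Cb_*^{3/4}N^{1/4}.$$

By (A.1) we also have $\int_EVp\sin y\le Cb_*$. Splitting $\int Vp\sin y$ over $E$ and $Q\setminus E$, we obtain

$$N^2\le C\big(b_*+b_*^{3/4}N^{1/4}\big). \tag{5.5}$$

By Lemma 3.2 the right side is at most $C(N^{5/2}+N^{17/8})$. Both exponents exceed $2$, so $N\ge c$. Returning to (5.5) and using (5.3), we conclude that

$$c\le\beta\le C,\qquad b_*\ge c. \tag{5.6}$$

Since $\langle\omega^2\rangle=\beta\alpha/\pi^2$, this proves the second claim in (5.1).

*The jets.* Let $v(x)=\int_0^\pi q\,dy$. The average of $u$ over $y$ is $\bar u=(0,-v/\pi)$. We have $v(0)=v(L)=0$, and on $[0,L]$

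$$v'=\int_0^\pi\omega\,dy,\qquad-v''=\int_0^\pi Vq\,dy\ge\Big|\int_0^\pi Vq\cos y\,dy\Big|=|a'|. \tag{5.7}$$

In particular $v$ is concave. By (A.1) and (5.6), $\max a\ge b_*/2\ge c$, whereas $\min a\le\beta/L\le C\alpha$. For small $\alpha$, (5.7) therefore gives $v'(0)-v'(L)\ge c$.

By (5.2) and (5.3), $\|v''\|_{L^2(0,L)}\le C$. So $|v'|\ge c$ on an interval of length $c$ at one end of $[0,L]$, and $\max v\ge c$. Concavity now gives

$$\int_0^Lv\,dx\ge cL,\qquad\int_0^Lv^2dx\ge cL. \tag{5.8}$$

This proves the first claim in (5.1).

Poincaré's inequality in $y$ gives $\langle|u-\bar u|^2\rangle\le\langle\omega^2\rangle\le C\alpha$. Hence $\langle|\bar u|^2\rangle\ge(1-C\alpha)\langle|u|^2\rangle$. By Lemma B.1, $\langle|u_{\rm low}|^2\rangle\ge6\pi^{-2}\langle|\bar u|^2\rangle$. The third claim follows.

Finally, by (5.8), (3.8) and (5.3),

$$\psi(0,\pi)-\psi(L,0)\ge\frac1\pi\int_0^Lv\,dx-2\pi\|p\|_\infty\ge cL-C,$$

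which is positive for small $\alpha$. ∎

**Corollary 5.2.** *There exist $\ell_0$ and $c>0$ with the following property. For every integer $\ell\ge\ell_0$ and all sufficiently small $\nu$, the equations*

$$-\nu\Delta u+(u\cdot\nabla)u+\nabla\mathsf P=(\sin\ell y,0),\qquad\operatorname{div}u=0,$$

*on the square torus $(\mathbb R/2\pi\mathbb Z)^2$ have a mean-zero solution with $\langle|u|^2\rangle\ge c\,\nu^{-2}\ell^{-4}$, more than three fifths of whose energy lies in the mode $(0,\sin x)$.*

*Proof.* Take $u(z)=\nu^{-1}\ell^{-2}\tilde u(\ell z)$, where $\tilde u$ is given by Theorem 5.1 with $\alpha=1/\ell$ and viscosity $\nu^2\ell^3$. Then note that $6/\pi^2>3/5$. ∎

## 6 Loss of smoothness on the separatrices

In this short section $g=\sin y$ and $0<\alpha<1$. We show that the limit flows are singular when their two saddles lie on different levels. This agrees with the internal layers computed in [Ok96] and with the results of [GL26] near the square torus.

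**Proposition 6.1.** *If $\psi\in\mathcal S$ and $\psi(0,\pi)\ne\psi(L,0)$, then $|F''(s)|\to\infty$ as $s$ tends to either saddle value, and $\omega\notin C^2(\mathbb T)$. This applies to every $\psi\in\mathcal S$ when $\alpha\le\alpha_0$.*

*Proof.* Let $s\in I$. If $F(s)>0$, the monotonicity of $F$ gives $\Gamma(s)\ge F(s)|\{\psi>s\}|>F(s)m(s)$. If $F(s)<0$, we argue in the same way on $\{\psi<s\}$. Thus $|F|F'<1$ on $I$. By (2.3),

$$\Gamma(s)F''(s)=\int_{\{\psi=s\}}\frac{F(s)F'(s)-\cos y}{|\nabla\psi|}. \tag{6.1}$$

Let $z_*$ be a saddle and $s_*=\psi(z_*)$. Since $|\cos y|=1$ at $z_*$, the numerator has a fixed sign and is bounded away from zero on a small disc around $z_*$, for $s$ near $s_*$.

The integral of $|\nabla\psi|^{-1}$ over the part of $\{\psi=s\}$ in this disc is the time that the flow spends there. It tends to infinity as $s\to s_*$, because $z_*$ is an equilibrium. Outside the disc, these level sets stay away from $\Lambda$ and contribute at most a constant times $\Gamma(s)$. Hence $|F''(s)|\to\infty$.

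Near a regular point of $\{\psi=s_*\}$ there is a $C^2$ curve $\gamma$ with $\psi(\gamma(s))=s$. Since $F=\omega\circ\gamma$, the function $\omega$ is not $C^2$. The last claim follows from Theorem 5.1. ∎

## A Appendix: Superharmonic functions on a strip

In this appendix we record some consequences of the formula for the Green function of a strip. Constants are absolute.

**Lemma A.1.** *Let $p$ be bounded and continuous on $\mathbb R\times[0,\pi]$ and vanish on the boundary. Assume that $k=-\Delta p$ is bounded and non-negative. Set $a(x)=\int_0^\pi k\sin y\,dy$ and $b(x)=\int_0^\pi p\sin y\,dy$. Then $-b''+b=a$, and*

$$b(x)=\frac12\int_{\mathbb R}e^{-|x-x'|}a(x')\,dx',\qquad b(x')\le e^{|x-x'|}b(x), \tag{A.1}$$

$$p(x,y)\ge\frac1{4\pi}\,b(x)\sin y, \tag{A.2}$$

$$\|p\|_{L^{3/2}((x-1,x+1)\times(0,\pi))}\le C\,b(x). \tag{A.3}$$

*Proof.* Testing the equation with $\sin y$ gives $-b''+b=a$. As $b$ is bounded, (A.1) follows. As $p$ is bounded, we have $p(z)=\int G(z,z')k(z')\,dz'$, where

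$$G(z,z')=\frac1{4\pi}\log\Big(1+\frac{2\sin y\,\sin y'}{\cosh(x-x')-\cos(y-y')}\Big).$$

The denominator is at most $2e^{|x-x'|}$, and $\log(1+\lambda)\ge\lambda/2$ for $0\le\lambda\le1$. So $G\ge(8\pi)^{-1}e^{-|x-x'|}\sin y\sin y'$, which gives (A.2).

For $|x-x'|\le2$, the denominator is at least $c|z-z'|^2$, and $\sin y\le\sin y'+|z-z'|$. With $\lambda=\sin y'/|z-z'|$, we get $G\le\log(1+C\lambda+C\lambda^2)\le C\lambda$. For $|x-x'|>2$, we have $G\le Ce^{-|x-x'|}\sin y'$. In all cases

$$G(z,z')\le Ce^{-|x-x'|}\big(1+|z-z'|^{-1}\big)\sin y'.$$

Since $|z|^{-1}$ is locally in $L^{3/2}(\mathbb R^2)$, Minkowski's inequality and (A.1) give (A.3). ∎

## B Appendix: The first mode of a concave function

In this appendix we prove the inequality responsible for the constant $6/\pi^2$ in (5.1). Norms are those of $L^2(0,L)$.

**Lemma B.1.** *If $v\in H^2(0,L)$ is concave and $v(0)=v(L)=0$, then*

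$$\int_0^Lv\sin\alpha x\,dx\ge\frac{\sqrt6}\pi\,\|v\|\,\|\sin\alpha x\|. \tag{B.1}$$

*Proof.* Consider first the tent function of height one with apex at $\lambda L$, where $0<\lambda<1$. Its squared norm is $L/3$, so the right side of (B.1) equals $L/\pi$. The left side equals

$$\frac L{\pi^2}\,\frac{\sin\pi\lambda}{\lambda(1-\lambda)}.$$

This is at least $L/\pi$, because $\sin\pi\lambda\ge\pi\lambda(1-\lambda)$.

A general $v$ is the integral of the Dirichlet Green function of $(0,L)$ against $-v''\ge0$. It is thus a non-negative mixture of tent functions. The left side of (B.1) is linear in $v$ and the right side is subadditive, so (B.1) follows. ∎
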